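# Uniqueness and global minimality of saddle-shaped solutions to nonlocal Allen–Cahn equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence and uniqueness of the saddle-shaped solution of $Lu=f(u)$ in $\mathbb R^{2m}$ for integro-differential operators whose kernels satisfy no ellipticity bounds. For $2m\ge 8$ and completely monotone kernels, we prove that on every bounded domain it is the only solution with its own exterior values. Hence it is a global minimizer. This covers $(-\Delta)^\gamma$ for all $\gamma\in(0,1]$. As a consequence, the fractional De Giorgi conjecture fails in dimensions nine and higher for every $\gamma\in(0,1)$.

## 1. Introduction

Let $n=2m$. For $x=(x',x'')\in\mathbb R^m\times\mathbb R^m$ put $x^\star=(x'',x')$ and
$$s=|x'|,\qquad t=|x''|,\qquad y=\frac{s+t}{\sqrt2},\qquad z=\frac{s-t}{\sqrt2},\qquad \mathcal O=\{z>0\}.$$
The Simons cone is $\{z=0\}$. We call a function *odd* or *even* if it depends only on $(y,z)$ and is odd or even in $z$. We study
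$$Lu=f(u),\qquad Lu(x)=-\kappa\Delta u(x)+\mathrm{P.V.}\!\int\big(u(x)-u(\tilde x)\big)K(x-\tilde x)\,d\tilde x,\tag{1}$$
where $\kappa\ge0$ and $K(x)=k(|x|^2)\ge0$. Solutions are distributional and, as in [11, §2.1], take values in $[-1,1]$. They are continuous by Lemma 1 below. A solution in $\mathbb R^n$ is *saddle-shaped* if it is odd and positive in $\mathcal O$.

### Previous results

**Uniqueness.** For the Laplacian, existence and uniqueness are due to Dang, Fife and Peletier [6] for $n=2$, and to Cabré and Terra [3] and Cabré [2] in general. For $(-\Delta)^\gamma$ they are due to Cinti [5] and to Felipe-Navarro and Sanz-Perela [9]. The most general nonlocal result I know is the main theorem of [11]. It assumes that $\kappa=0$, that $k$ is strictly convex, that $K$ is comparable to $|x|^{-n-2\gamma}$, and that $f\in C^1$ is strictly concave in $(0,1)$.

**Stability.** For the Laplacian and the fractional Laplacian, the saddle solution is unstable when $n=4,6$ [3, 5] and stable when $n\ge14$ [2, 9]. Liu, Wang and Wei [14] proved stability for $n=8,10,12$ for the equation $-\Delta u=u-u^3$.

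**Minimality.** Lee and Sarnataro [13] recently proved that the saddle solution of $-\Delta u=u-u^3$ is a global minimizer for $n\ge8$. The Simons cone in $\mathbb R^8$ minimizes the fractional perimeter: this is due to Novaga and Paolini [15] for orders close to one, and to del Pino and Wei [8] for all orders.

For the nonlocal equation, stability for $n=8,10,12$ and minimality for $n\ge8$ are posed as open problems in [11]. To my knowledge they have remained open, and minimality was not known in any dimension.

### New results

We use the following hypotheses.

- **(K)** $k$ is convex on $(0,\infty)$, $\int\min(1,|x|^2)K<\infty$, and either $\kappa>0$ or $\int K=\infty$.
- **(F)** $f$ is odd and Lipschitz on $[-1,1]$, $f(1)=0$, and $f(r)/r$ is strictly decreasing on $(0,1]$.
- **(C)** $k$ is completely monotone and $f$ is concave on $[0,1]$.

**Theorem A.** *Assume (K) and (F). For every $m\ge1$, equation (1) has exactly one saddle-shaped solution $u$. It satisfies $|u|<1$.*

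This contains the existence and uniqueness theorem of [11]. It also allows compactly supported kernels, kernels of order zero, mixed local and nonlocal operators, and nonconcave $f$.

To state the main result, let
$$\mathcal E(v,\eta)=\kappa\int\nabla v\cdot\nabla\eta+\frac12\iint (v(x)-v(\tilde x))(\eta(x)-\eta(\tilde x))K(x-\tilde x).$$
Let $\mathcal H=\{\phi\in L^2:\mathcal E(\phi,\phi)<\infty\}$, and let $\mathcal H_0(\Omega)$ consist of those $\phi\in\mathcal H$ that vanish a.e. outside $\Omega$. With $W(r)=\int_r^1f$, the energy is
$$E(v;\Omega)=\int_\Omega\Big(\frac\kappa2|\nabla v|^2+W(v)\Big)+\frac14\iint_{\mathbb R^{2n}\setminus(\Omega^c)^2}(v(x)-v(\tilde x))^2K(x-\tilde x).$$

**Theorem B.** *Assume (K), (F), (C) and $2m\ge8$. Let $u$ be the saddle-shaped solution and $\Omega$ a bounded open set. Let $v\in u+\mathcal H_0(\Omega)$ satisfy $|v|\le1$. No symmetry of $v$ or $\Omega$ is assumed.*

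1. *If $\mathcal E(v,\eta)\le\int f(v)\eta$ for all $0\le\eta\in\mathcal H_0(\Omega)$, then $v\le u$. The reverse inequality implies $v\ge u$. In particular, $u$ is the only weak solution in $\Omega$ with its exterior values.*
2. *$E(v;\Omega)>E(u;\Omega)$ unless $v=u$. Thus $u$ is a global minimizer.*
3. *If $f\in C^1$, then $u$ is stable: $\mathcal E(\eta,\eta)\ge\int f'(u)\eta^2$ for all $\eta\in C_c^\infty(\mathbb R^n)$.*

By truncation, $u$ also minimizes without the constraint $|v|\le 1$, for any nonnegative extension of $W$. The bound $2m\ge8$ is sharp by the instability results above.

By Bernstein's theorem, the operators in Theorem B are exactly those of the form $\varphi(-\Delta)$, where $\varphi$ is an unbounded Bernstein function with $\varphi(0)=0$. Examples are $(-\Delta)^\gamma$ for $0<\gamma\le1$, sums of these, $(1-\Delta)^\gamma-1$, and $\log(1-\Delta)$. Even for $L=-\Delta$, Theorem B extends the minimality result of [13] from $u-u^3$ to general concave $f$.

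**Theorem C.** *Let $L=\varphi(-\Delta)$ and $f$ be as in Theorem B. In every dimension $d\ge9$, the equation $Lv=f(v)$ has a bounded entire solution that is strictly increasing in $x_d$ and is not one-dimensional.*

For the classical Allen–Cahn equation this is due to del Pino, Kowalczyk and Wei [7]. A fractional counterexample for $\gamma>1/2$ was announced in [4]. I know of no earlier result covering all $\gamma$.

**Corollary D.** *Let $k$ be completely monotone, with $\int K=\infty$ and $\int\min(1,|x|)K<\infty$. For every $m\ge4$ and every ball $B$, the set $\mathcal O$ minimizes*
$$\operatorname{Per}_K(F;B)=\frac12\iint_{\mathbb R^{2n}\setminus(B^c)^2}|1_F(x)-1_F(\tilde x)|\,K(x-\tilde x)$$
*among sets $F$ that agree with $\mathcal O$ outside $B$.*

For $m=4$ and fractional kernels this recovers the minimality proved in [8].

I do not prove Theorem B for merely convex $k$, nor that the solutions in Theorem C tend to $\pm1$ as $x_d\to\pm\infty$.

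### Method

From Lee and Sarnataro [13] I take the idea of splitting an extremal solution into odd and even parts, showing that these are monotone in opposite senses, and inserting them into a conservation law. Their proof uses the local stress–energy tensor and sharp asymptotics of entire minimizers. Here these are replaced by three ingredients:

- a divergence-free vector field whose symmetrized gradient has nonpositive entries (Lemma 6);
- a resulting inequality for the heat semigroup (Lemma 7);
- an iteration in a ball whose exterior terms have a favourable sign (Proposition 8).

No asymptotic expansion or extension problem is needed.

## 2. Reduction to a convolution equation

Assume (K) and (F) from now on. Fix $M>\operatorname{Lip}f$ and put
$$g(r)=r+f(r)/M\quad(|r|\le1),\qquad g(r)=\operatorname{sign}r\quad(|r|>1).$$
Then $g$ is odd, Lipschitz and nondecreasing. It is strictly increasing on $[-1,1]$, and $g(r)/r$ is strictly decreasing on $(0,\infty)$. Under (C), $g$ is concave on $[0,\infty)$.

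The symbol of $L$ is $\psi(\xi)=\kappa|\xi|^2+\int(1-\cos x\cdot\xi)K(x)\,dx$. By (K) and the Riemann–Lebesgue lemma, $\psi(\xi)\to\infty$ as $|\xi|\to\infty$. Let $G_\tau$ be the kernel of $P_\tau=e^{\tau\Delta}$.

**Lemma 1.** *There is a probability density $J(x)=j(|x|^2)$ with $\widehat J=M/(M+\psi)$. Writing $J\phi=J*\phi$, we have:*

*(a) $j$ is convex on $(0,\infty)$ and is not affine on any interval $(0,\rho)$.*

*(b) Under (C), $J=\int G_\tau\,\beta(d\tau)$ for a probability measure $\beta$ on $(0,\infty)$.*

*(c) A function $u:\mathbb R^n\to[-1,1]$ solves (1) if and only if $u=Jg(u)$.*

In particular, $j$ is nonincreasing, positive near $0$, and strictly decreasing where it is positive. Since $J\in L^1$, the family $\{Jw:|w|\le1\}$ is uniformly equicontinuous.

*Proof.* Let $\mathcal K$ be the class of bounded, continuous, integrable, nonnegative functions $F(x)=h(|x|^2)$ with $h$ convex. We first show that $\mathcal K$ is closed under convolution. Convexity gives
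$$\sum_{e,e'=\pm1}ee'\,h(c+eA+e'B)\ge0\qquad(A,B\ge0,\ A+B\le c).\tag{2}$$
Let $\mathcal P$ be the class of bounded functions that are antisymmetric in $x_1$ and in $x_2$, and nonnegative on $\{x_1,x_2>0\}$. Folding the convolution integral onto this quadrant and using (2) gives $\mathcal K*\mathcal P\subset\mathcal P$.

For $p,q>0$ put
$$\square F(x)=\sum_{e,e'=\pm1}ee'\,F(x_1+ep,x_2+e'q,x_3,\dots).$$
A bounded continuous function $F=h(|x|^2)$ has convex profile $h$ if and only if $\square F\in\mathcal P$ for all $p,q$. One direction is (2). For the other, the choice $p=q$, $x_1=x_2$ gives midpoint convexity. Since $\square(F_1*F_2)=F_1*\square F_2$, the class $\mathcal K$ is closed under convolution.

By (K), $k(r)=\int(\rho-r)_+\,k''(d\rho)$. Define
$$K_i(x)=\kappa\, i\,G_{1/i}(x)+\int_{[1/i,i]}(\rho-|x|^2)_+\,k''(d\rho),\qquad\Lambda_i=\int K_i .$$
Then $K_i\in\mathcal K$, and $\psi_i:=\Lambda_i-\widehat K_i\to\psi$ pointwise. The probability measures
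$$J_i=\frac{M}{M+\Lambda_i}\sum_{l\ge0}\frac{K_i^{*l}}{(M+\Lambda_i)^l}=\frac{M}{M+\Lambda_i}\,\delta_0+j_i(|x|^2)\,dx$$
have Fourier transforms $M/(M+\psi_i)$. By Lévy's continuity theorem they converge weakly to a probability measure $J$ with $\widehat J=M/(M+\psi)$.

Each $j_i$ is convex and nonincreasing, and $j_i(r^2)\le|B_r|^{-1}$. A subsequence therefore converges locally uniformly on $(0,\infty)$ to a convex function $j$. Thus $J=c\delta_0+j(|x|^2)\,dx$, and $c=0$ because $\widehat J\to0$ at infinity.

If $j$ were affine near $0$, then $\int\phi\,J\Delta^2\phi=0$ for every smooth $\phi$ with sufficiently small support. This contradicts $\widehat J>0$ and proves (a).

For (b) we use two standard facts [16]: completely monotone functions are the Laplace transforms of positive measures, and a completely monotone function of a Bernstein function is completely monotone. The first gives $K=\int G_\tau\,\varrho(d\tau)$ with $\varrho\ge0$. Hence $\psi(\xi)=\varphi(|\xi|^2)$ for the Bernstein function $\varphi(\lambda)=\kappa\lambda+\int(1-e^{-\lambda\tau})\varrho(d\tau)$. Then $M/(M+\varphi)$ is completely monotone, equals $1$ at $0$, and vanishes at infinity. So it is the Laplace transform of a probability measure $\beta$ on $(0,\infty)$.

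For (c), note that $L:W^{2,1}\to L^1$ is bounded, so (1) may be tested with functions in $W^{2,1}$. The equation reads $(L+M)u=Mg(u)$, and $(L+M)J\zeta=J(L+M)\zeta=M\zeta$ for $\zeta\in C_c^\infty$. Both implications follow. ∎

## 3. Proof of Theorem A

Write $x=(se',te'')$ and $\tilde x=(\tilde s\tilde e',\tilde t\tilde e'')$ with unit vectors $e',e'',\tilde e',\tilde e''$. Put
$$U=\tfrac12(e'\cdot\tilde e'+e''\cdot\tilde e''),\qquad V=\tfrac12(e'\cdot\tilde e'-e''\cdot\tilde e''),$$
and let $\mathbb E$ denote the average over $\tilde e',\tilde e''\in S^{m-1}$. We have $|U|+|V|\le1$. The law of $(U,V)$ is invariant under a change of sign of either variable, and its support contains $(\pm1,0)$.

For $x,\tilde x\in\mathcal O$ put
$$p_\pm=y\tilde y\pm z\tilde z,\qquad q_\pm=z\tilde y\pm y\tilde z.$$
Then $x\cdot\tilde x=p_+U+q_+V$. Replacing $\tilde z$ by $-\tilde z$ replaces $(p_+,q_+)$ by $(p_-,q_-)$. Moreover,
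$$|p_-|<p_+,\qquad|q_-|<q_+\le p_+.\tag{3}$$

The next lemma is a variant of the kernel inequality of [10].

**Lemma 2.** *There is a symmetric kernel $J_{\rm o}\ge0$ on $\mathcal O\times\mathcal O$ such that $J\phi(x)=\int_{\mathcal O}J_{\rm o}(x,\tilde x)\phi(\tilde x)\,d\tilde x$ for all bounded odd $\phi$ and all $x\in\mathcal O$. For each $x\in\mathcal O$, we have $J_{\rm o}(x,\cdot)>0$ a.e. near $x$.*

*Proof.* Let $c=|x|^2+|\tilde x|^2$ and $\Phi(p,q)=\mathbb E\,j(c-2pU-2qV)$. The representation holds with the symmetric kernel $J_{\rm o}=\Phi(p_+,q_+)-\Phi(p_-,q_-)$.

Outside a null set, $c-2p_+=(y-\tilde y)^2+(z-\tilde z)^2>0$. Then $\Phi$ is finite and convex on $[-p_+,p_+]^2$, and is invariant under a change of sign of either variable. By (3), for some $\lambda\in(0,1)$,
$$\Phi(p_-,q_-)\le\Phi(\lambda p_+,\lambda q_+)\le\lambda\Phi(p_+,q_+)+(1-\lambda)\Phi(0,0).$$
By Jensen's inequality, $\Phi(0,0)\le\Phi(p_+,q_+)$, strictly unless $j$ is affine on $[c-2p_+,c+2p_+]$. As $\tilde x\to x$ these intervals exhaust $(0,4|x|^2)$, so Lemma 1(a) gives strict inequality near $x$. ∎

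Put $c_*=1/(2g(\frac12))<1$, so that
$$r\le c_*\,g(r)\qquad\text{for }0\le r\le\tfrac12.\tag{4}$$
A *box* is a set $\Pi=\{s_0<s<s_0+R_*,\ t_0<t<t_0+R_*\}$ with $t_0\ge0$ and $s_0\ge t_0+R_*$. The number $R_*$ is fixed by the next lemma.

**Lemma 3.** *For $R_*$ large enough, the following holds for every box $\Pi$. If $w$ is bounded, odd, nonnegative in $\mathcal O$ and positive in $\Pi$, then $Jw\le c_*w$ cannot hold throughout $\Pi$.*

*Proof.* Suppose it does. By the symmetry of $J_{\rm o}$ and the inequality $r+1/r\ge2$,
$$\iint_{\Pi\times\Pi}J_{\rm o}\le\iint_{\Pi\times\Pi}J_{\rm o}(x,\tilde x)\frac{w(\tilde x)}{w(x)}\le c_*|\Pi|.$$
On the other hand, $\Pi$ is a product of two annuli of width $R_*$, so $|\Pi\setminus(\Pi+\xi)|\le4m|\xi||\Pi|/R_*$. Hence
$$\iint_{\Pi\times\Pi}J_{\rm o}=\int_\Pi J(1_\Pi-1_{\Pi^\star})\ge\int_\Pi(2J1_\Pi-1)\ge|\Pi|\Big(1-2\int J(\xi)\min\Big\{1,\frac{4m|\xi|}{R_*}\Big\}d\xi\Big).$$
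The last factor tends to $1$ as $R_*\to\infty$, a contradiction. ∎

**Existence.** Define
$$u_0=\operatorname{sign}z,\qquad u_{i+1}=Jg(u_i).\tag{5}$$
By Lemma 2 and induction, $0<u_{i+1}\le u_i\le1$ in $\mathcal O$. By equicontinuity, $u_i$ converges locally uniformly to an odd solution $u$, with $u\ge0$ in $\mathcal O$.

Fix a box $\Pi$. If $u_i\le\frac12$ in $\Pi$, then $Jg(u_i)\le u_i\le c_*g(u_i)$ there, contrary to Lemma 3. Hence $\max_{\overline\Pi}u\ge\frac12$. By Lemma 2, the zero set of $u$ is open and closed in the connected set $\{(s,t):s>t\ge0\}$. So $u>0$ in $\mathcal O$. Similarly, $\{u=1\}$ is open and closed in $\mathbb R^n$, hence empty. Thus $|u|<1$.

**Lemma 4.** *Every saddle-shaped solution $u$ satisfies $\inf_{\{z\ge\varepsilon\}}u>0$ for each $\varepsilon>0$.*

*Proof.* Otherwise there are points $x_i=(s_ie_1,t_ie_1)$ with $z(x_i)\ge\varepsilon$ and $u(x_i)\to0$. Necessarily $|x_i|\to\infty$. By (4) and Lemma 3, applied with $s_0=s_i+R_*$ and $t_0=t_i$, we have $u\ge\frac12$ somewhere in $B_{3R_*}(x_i)$. So a subsequence of $u(x_i+\cdot)$ converges locally uniformly to a function $u_\infty=Jg(u_\infty)$ with $u_\infty(0)=0$ and $u_\infty\not\equiv0$. We may assume that $z(x_i)\to z_\infty\in[\varepsilon,\infty]$.

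If $z_\infty=\infty$, then $u_\infty\ge0$. Its zero set is then open and closed, a contradiction.

If $z_\infty<\infty$, then $s_i,t_i\to\infty$. Hence $|s_ie_1+\xi'|=s_i+\xi_1'+o(1)$, and likewise for $t_i$. By uniform continuity, $u_\infty$ is nonnegative in the half-space $\Sigma=\{\xi_1'-\xi_1''>-\sqrt2z_\infty\}$ and antisymmetric under the reflection $\#$ in $\partial\Sigma$. The kernel $J(\xi-\tilde\xi)-J(\xi-\tilde\xi^\#)$ is nonnegative on $\Sigma\times\Sigma$ and positive near the diagonal. So the zero set of $u_\infty$ is open and closed in $\Sigma$. It contains $0$, which is again a contradiction. ∎

**Uniqueness.** As in [2, 11], we treat a narrow neighbourhood of the cone separately. Let $u_1,u_2$ be saddle-shaped solutions, and put $w_i=g(u_i)$ and $\ell=\operatorname{Lip}g$.

We have $|\{|z|<\varepsilon\}\cap B_\rho(x)|\le C\rho^{n-1}\varepsilon$ uniformly in $x$. Since $J\in L^1$, we can fix $\varepsilon$ so that $\ell\,J1_{\{|z|<\varepsilon\}}\le\frac12$ everywhere. By Lemma 4,
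$$\lambda=\max\Big\{1,\ \sup_{\{z\ge\varepsilon\}}w_2/w_1\Big\}<\infty .$$
The odd function $\phi=w_2-\lambda w_1$ is nonpositive on $\{z\ge\varepsilon\}$. In $\mathcal O$, Lemma 2 gives
$$\phi\le g(u_2)-g(\lambda u_1)\le\ell\,(J\phi)_+\le\tfrac12\sup_{\mathcal O}\phi_+.$$
Thus $\phi\le0$ in $\mathcal O$, and so $u_2\le\lambda u_1$ there.

Suppose $\lambda>1$, and let $\delta=\inf_{\{z\ge\varepsilon\}}u_1>0$. On $\{z\ge\varepsilon\}$,
$$\frac{w_2}{w_1}\le\max_{\delta\le r\le1}\frac{g(\lambda r)}{g(r)}<\lambda,$$
which contradicts the definition of $\lambda$. Hence $u_2\le u_1$ in $\mathcal O$. Exchanging $u_1$ and $u_2$ proves Theorem A. ∎

## 4. Two properties of the heat flow

Let $Q=\{(y,z):0<z<y\}$, ordered componentwise. We use two classes of bounded Borel functions:

- $\mathcal S$ consists of the odd functions that are nonnegative and nondecreasing on $Q$.
- $\mathcal T$ consists of the even functions that are nonnegative and nonincreasing on $Q$.

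Both are closed under bounded pointwise limits.

**Lemma 5.** *$P_\tau\mathcal S\subset\mathcal S$ and $P_\tau\mathcal T\subset\mathcal T$.*

*Proof.* First let $\phi$ be bounded and Lipschitz, with $\phi(y,-z)=\epsilon\,\phi(y,z)$ and $\epsilon=\pm1$. We use $\nabla P_\tau\phi=P_\tau\nabla\phi$ together with
$$\nabla y(x)\cdot\nabla y(\tilde x)=\nabla z(x)\cdot\nabla z(\tilde x)=U,\qquad\nabla y(x)\cdot\nabla z(\tilde x)=\nabla z(x)\cdot\nabla y(\tilde x)=V.$$
Averaging over the angles and folding onto $\mathcal O$ gives, for $(y,z)\in Q$,
$$\begin{pmatrix}\partial_yP_\tau\phi\\ \partial_zP_\tau\phi\end{pmatrix}(x)=\int_{\mathcal O}\frac{e^{-(|x|^2+|\tilde x|^2)/4\tau}}{(4\pi\tau)^m}\begin{pmatrix}A_++\epsilon A_-&B_+-\epsilon B_-\\ B_++\epsilon B_-&A_+-\epsilon A_-\end{pmatrix}\begin{pmatrix}\phi_y\\ \phi_z\end{pmatrix}(\tilde x)\,d\tilde x,$$
where
$$A_\pm=\mathbb E\Big[U\sinh\frac{p_\pm U}{2\tau}\cosh\frac{q_\pm V}{2\tau}\Big],\qquad B_\pm=\mathbb E\Big[V\cosh\frac{p_\pm U}{2\tau}\sinh\frac{q_\pm V}{2\tau}\Big].$$
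By (3), $|A_-|\le A_+$ and $|B_-|\le B_+$. So the matrix has nonnegative entries, and monotonicity on $Q$ is preserved. Nonnegativity is clear in the even case. In the odd case it follows from monotonicity in $z$.

For general $\phi\in\mathcal S$, put
$$\phi_i(y,z)=\inf_{(\tilde y,\tilde z)\in Q}\big[\phi(\tilde y,\tilde z)+i(y-\tilde y)_++i(z-\tilde z)_+\big].$$
These functions are Lipschitz, nondecreasing and uniformly bounded. They converge to $\phi$ at its continuity points, hence a.e. Apply the first part to the odd extension of $\min(\phi_i,iz)$ and let $i\to\infty$. For $\phi\in\mathcal T$, use the even extension of $-(-\phi)_i$. ∎

From now on $m\ge4$. Put
$$\nu=m-1,\qquad D=y^2-z^2,\qquad d\mu=D^\nu\,dy\,dz,\qquad\operatorname{div}_\mu Y=D^{-\nu}\operatorname{div}(D^\nu Y).$$
A smooth odd or even function on $\mathbb R^n$ is a smooth function of $(y,z)\in\overline Q$, and its Laplacian is $\operatorname{div}_\mu\nabla$ in these variables.

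Define the vector field
$$X=b\,\partial_y+a\,\partial_z,\qquad a=\frac1{y^2},\qquad b=\nu\int_0^1\frac{z\,\lambda^{\nu-1}\,d\lambda}{(\lambda y^2+(1-\lambda)z^2)^{3/2}}.$$

**Lemma 6.** *The coefficients of $X$ are $C^1$ on $\overline Q\setminus\{0\}$ and homogeneous of degree $-2$, and $b(y,0)=0$. In $Q$,*
$$\operatorname{div}_\mu X=0,\qquad a>0,\qquad b\ge0,\qquad a_z=0,\qquad b_y\le0,\qquad a_y+b_z\le0.$$

*Proof.* The first derivatives of the integrand are bounded by $C\lambda^{\nu-5/2}y^{-3}$, which gives the regularity.

Let $\Psi=\int_z^y\eta^{-2}(\eta^2-z^2)^\nu\,d\eta$. Then $\Psi_y=D^\nu a$. The substitution $\eta^2=z^2+\lambda D$ gives
$$-\Psi_z=2\nu z\int_z^y\eta^{-2}(\eta^2-z^2)^{\nu-1}\,d\eta=D^\nu b.$$
Hence $\operatorname{div}_\mu X=0$.

Only the last inequality remains to be checked. Differentiating the denominator in $z$ contributes a negative term, so
$$b_z\le\nu\int_0^1\frac{\lambda^{\nu-1}\,d\lambda}{(\lambda y^2)^{3/2}}=\frac{\nu}{\nu-3/2}\,y^{-3}\le2y^{-3}=-a_y.$$
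The second inequality holds precisely because $\nu\ge3$, that is, $2m\ge8$. ∎

Let $\omega=(1+|x|^2)^{-m}$. If $h\in C^1(\overline Q)$, $|h|\le C\omega$ and $Xh\in L^1(\mu)$, then
$$\int_QXh\,d\mu=-\int_0^\infty h(y,0)\,y^{2\nu-2}\,dy.\tag{6}$$
This is the divergence theorem. The weight $D^\nu$ vanishes on $\{z=y\}$. The flux through $\{y=\rho\}$ is $O(\rho^{2\nu-1}(1+\rho^2)^{-m})$, which tends to zero as $\rho\to0$ and as $\rho\to\infty$.

**Lemma 7.** *Let $S\in\mathcal S$, and let $T\in\mathcal T$ have bounded support. Then $XP_\tau S\ge0\ge XP_\tau T$ in $Q$. With $C$ independent of $\tau>0$,*
$$P_\tau T\le C\omega,\qquad\int_Q\omega\,XP_\tau S\,d\mu\le C,\qquad\int_Q|XP_\tau T|\,d\mu\le C.\tag{7}$$
*Moreover,*
$$\int_Q\big(T\,XP_\tau S+S\,XP_\tau T\big)\,d\mu\ge0.\tag{8}$$

*Proof.* The signs follow from Lemmas 5 and 6. The first bound in (7) follows from $G_\tau(x)\le C|x|^{-n}$ and $P_\tau T\le\|T\|_\infty$. For the second, apply (6) to $h=\omega P_\tau S$ and use $X\omega\in L^1(\mu)$. For the third, apply (6) to $h=P_\tau T$.

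For $0<\rho<\tau$ put $\sigma=P_\rho S$ and $\theta=P_{\tau-\rho}T$. All derivatives of $\sigma$ are bounded, and all derivatives of $\theta$ have Gaussian decay, locally uniformly in $\rho$. Both $\sigma$ and $\Delta\sigma$ vanish on $\{z=0\}$. So (6) gives
$$I(\rho):=\int_Q\theta\,X\sigma\,d\mu=-\int_Q\sigma\,X\theta\,d\mu$$
and
$$I'(\rho)=\int_Q(\theta\,X\Delta\sigma-\Delta\theta\,X\sigma)\,d\mu=-\int_Q(\Delta\sigma\,X\theta+\Delta\theta\,X\sigma)\,d\mu.$$

Let $Y=(X\theta)\nabla\sigma+(X\sigma)\nabla\theta-(\nabla\sigma\cdot\nabla\theta)X$. Since $\operatorname{div}_\mu X=0$ and $a_z=0$,
$$\operatorname{div}_\mu Y=\Delta\sigma\,X\theta+\Delta\theta\,X\sigma+2b_y\sigma_y\theta_y+(a_y+b_z)(\sigma_y\theta_z+\sigma_z\theta_y).$$
On $\{z=0\}$ we have $b=\sigma_y=\theta_z=0$, so the normal component of $Y$ vanishes there. The other boundary terms vanish as in (6). Therefore
$$I'(\rho)=\int_Q\big[2b_y\sigma_y\theta_y+(a_y+b_z)(\sigma_y\theta_z+\sigma_z\theta_y)\big]\,d\mu.$$
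By Lemma 5, $\sigma_y,\sigma_z\ge0\ge\theta_y,\theta_z$. So $I'\ge0$ by Lemma 6.

By dominated convergence, $I(\tau-)=\int_QT\,XP_\tau S\,d\mu$ and $I(0+)=-\int_QS\,XP_\tau T\,d\mu$. This proves (8). ∎

## 5. The comparison principle

Assume now the hypotheses of Theorem B. By Lemmas 1(b) and 5, $J$ preserves $\mathcal S$ and $\mathcal T$. The iteration (5) then shows that $u$ and $g(u)$ belong to $\mathcal S$.

**Proposition 8.** *Let $\Omega$ be bounded and let $w:\mathbb R^n\to[-1,1]$ be measurable. Suppose that $w\le g(Jw)$ a.e. in $\Omega$ and $w\le g(u)$ a.e. outside $\Omega$. Then $w\le g(u)$ a.e. The same holds with all three inequalities reversed.*

*Proof.* The last assertion follows from the first, applied to $-w(x^\star)$.

**Step 1: the maximal solution in a ball.** Choose $B_R\supset\Omega$. Define $w_i=g(u)$ outside $B_R$, and
$$w_0=1,\qquad w_{i+1}=g(Jw_i)\qquad\text{in }B_R.$$
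By induction, $w_i\ge w_{i+1}$ and $w_i\ge\max(w,g(u))$ a.e. The limit $\bar w$ depends only on $(y,z)$. It equals $g(J\bar w)$ in $B_R$ and $g(u)$ outside $B_R$.

Write $\bar w=S+T$ with $S$ odd and $T$ even. It suffices to prove that $T=0$ a.e. Indeed, $\bar w-g(u)$ is then odd and nonnegative, hence zero.

**Step 2: monotonicity.** For $\sigma,\theta\ge0$ put
$$N(\sigma,\theta)=\tfrac12\big[g(\sigma+\theta)+g(\sigma-\theta)\big].$$
This function is nondecreasing in $\sigma$. It is nonincreasing in $\theta$, because $g'(\sigma+\theta)\le g'(|\sigma-\theta|)$ a.e. by concavity. In particular,
$$0=N(0,\theta)\le N(\sigma,\theta)\le N(\sigma,0)=g(\sigma).\tag{9}$$
Let $S_i,T_i$ be the odd and even parts of $w_i$. In $\mathcal O$,
$$(S_{i+1},T_{i+1})=\begin{cases}\big(N(JS_i,JT_i),\,N(JT_i,JS_i)\big)&\text{in }B_R,\\ \big(g(u),\,0\big)&\text{outside }B_R.\end{cases}$$

We claim that $S_i\in\mathcal S$, $T_i\in\mathcal T$, and $S_i\le g(u)$ in $\mathcal O$. Since $|x|^2=y^2+z^2$ is increasing on $Q$, this holds for $S_0=g(u)1_{B_R^c}$ and $T_0=1_{B_R}$.

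Suppose it holds for $i$. Then $N(JS_i,JT_i)$ is nonnegative and nondecreasing on $Q$, while $N(JT_i,JS_i)$ is nonnegative and nonincreasing. By Lemma 2, $JS_i\le Jg(u)=u$ in $\mathcal O$. So (9) gives $N(JS_i,JT_i)\le g(u)$. On leaving $B_R$, therefore, $S_{i+1}$ can only jump up and $T_{i+1}$ can only jump down. This proves the claim for $i+1$.

In the limit, $S\in\mathcal S$ and $T\in\mathcal T$. Put $\sigma=JS$ and $\theta=JT$. Then
$$\begin{aligned}S&=N(\sigma,\theta),&T&=N(\theta,\sigma)&&\text{in }Q\cap B_R,\\ S&=g(u)\ge N(\sigma,\theta),\quad&T&=0&&\text{in }Q\setminus B_R.\end{aligned}\tag{10}$$

**Step 3: a conservation law.** The functions
$$\sigma_\varepsilon=\int_{(\varepsilon,\infty)}P_\tau S\,\beta(d\tau),\qquad\theta_\varepsilon=\int_{(\varepsilon,\infty)}P_\tau T\,\beta(d\tau)$$
are smooth and converge pointwise to $\sigma$ and $\theta$ as $\varepsilon\downarrow0$. By Lemma 7, $0\le\theta_\varepsilon\le C\omega$, and on $Q$ we have monotone limits
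$$0\le X\sigma_\varepsilon\uparrow\dot\sigma,\qquad0\ge X\theta_\varepsilon\downarrow\dot\theta,\qquad\text{with }\omega\dot\sigma,\ \dot\theta\in L^1(\mu).$$
Integrating (8) against $\beta$ gives
$$\int_Q(T\dot\sigma+S\dot\theta)\,d\mu\ge0.\tag{11}$$

Now let $h=\frac12\int_{\sigma_\varepsilon-\theta_\varepsilon}^{\sigma_\varepsilon+\theta_\varepsilon}g(r)\,dr$. This function is $C^1$, satisfies $|h|\le\theta_\varepsilon$, and vanishes on $\{z=0\}$. Also
$$Xh=N(\theta_\varepsilon,\sigma_\varepsilon)\,X\sigma_\varepsilon+N(\sigma_\varepsilon,\theta_\varepsilon)\,X\theta_\varepsilon .$$
By (9), $|Xh|\le C\omega\dot\sigma+|\dot\theta|$. So (6) and dominated convergence give
$$\int_Q\big(N(\theta,\sigma)\dot\sigma+N(\sigma,\theta)\dot\theta\big)\,d\mu=0.\tag{12}$$

**Step 4: conclusion.** Subtract (11) from (12) and use (10):
$$\int_{Q\setminus B_R}\Big[N(\theta,\sigma)\,\dot\sigma+\big(g(u)-N(\sigma,\theta)\big)\,|\dot\theta|\Big]\,d\mu\le0.$$
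Both terms are nonnegative. Hence $N(\theta,\sigma)\dot\sigma=0$ a.e. in $Q\setminus B_R$.

Suppose that $T$ is not zero a.e. Then $\theta>0$ everywhere, since $J>0$. The numbers $\sigma\pm\theta$ lie in $[-1,1]$, where $g$ is strictly increasing. So
$$N(\theta,\sigma)=\tfrac12[g(\sigma+\theta)-g(\sigma-\theta)]>0,$$
and $\dot\sigma=0$ a.e. in $Q\setminus B_R$.

Since $0\le a\,\partial_z\sigma_\varepsilon\le\dot\sigma$ and $\sigma_\varepsilon(y,0)=0$, we obtain $\sigma_\varepsilon=0$ on $Q\cap\{y>R\}$. Hence $JS=0$ there. But $S=g(u)>0$ there, and $S\ge0$ in $\mathcal O$. This contradicts Lemma 2. ∎

## 6. Proofs of Theorem B and Corollary D

We first check that $u$ has locally finite energy. Its mollifications $u_\delta$ satisfy $|Lu_\delta|\le\|f\|_\infty$ and
$$\kappa|\nabla u_\delta|^2+\frac12\int(u_\delta(x)-u_\delta(\tilde x))^2K(x-\tilde x)\,d\tilde x=u_\delta Lu_\delta-\tfrac12L(u_\delta^2).$$
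Integrate against a cutoff $0\le\zeta\in C_c^\infty$, use $L\zeta\in L^1$, and let $\delta\to0$. This gives $E(u;B)<\infty$ for every ball $B$.

By mollification, $\mathcal E(u,\eta)=\int f(u)\eta$ for all compactly supported $\eta\in\mathcal H$. Consequently, for $\phi=v-u\in\mathcal H_0(\Omega)$,
$$E(v;\Omega)-E(u;\Omega)=\tfrac12\mathcal E(\phi,\phi)+\int_\Omega\big[W(u+\phi)-W(u)+f(u)\phi\big].\tag{13}$$

**Proof of (1).** By the symmetry $v\mapsto-v(x^\star)$, it suffices to treat subsolutions. We use that $\mathcal E(\eta_1,\eta_2)\le0$ whenever $\eta_1,\eta_2\ge0$ and $\eta_1\eta_2=0$.

Given $0\le\eta\in\mathcal H$, put $\eta_\varepsilon=\min(\eta,\phi_+/\varepsilon)\in\mathcal H_0(\Omega)$ and $\chi=\eta-\phi_+/\varepsilon$. Then $\eta=\eta_\varepsilon+\chi_+$, and
$$\mathcal E(\phi_+,\eta_\varepsilon)\le\mathcal E(\phi,\eta_\varepsilon)\le\int(f(v)-f(u))\,\eta_\varepsilon,$$
$$\mathcal E(\phi_+,\chi_+)=\varepsilon\,\mathcal E(\eta-\chi,\chi_+)\le\varepsilon\big[\mathcal E(\eta,\chi_+)-\mathcal E(\chi_+,\chi_+)\big]\le\tfrac\varepsilon4\,\mathcal E(\eta,\eta).$$
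Adding these and letting $\varepsilon\to0$ gives
$$\mathcal E(\phi_+,\eta)\le\int\big(f(u+\phi_+)-f(u)\big)\eta .$$

Take $\eta=J\zeta$ with $0\le\zeta\in L^2$. Since $\mathcal E(\phi_+,J\zeta)+M\int\phi_+J\zeta=M\int\phi_+\zeta$, we obtain
$$\phi_+\le J\big[g(u+\phi_+)-g(u)\big],\qquad\text{that is,}\qquad u+\phi_+\le Jg(u+\phi_+).$$
So $w=g(u+\phi_+)$ satisfies $w\le g(Jw)$ and equals $g(u)$ outside $\Omega$. Proposition 8 gives $\phi_+=0$.

**Proof of (2) and (3).** Since $\psi\to\infty$ and $\Omega$ is bounded, $\mathcal H_0(\Omega)$ embeds compactly in $L^2$. By (13), the energy attains its minimum over $\{v\in u+\mathcal H_0(\Omega):|v|\le1\}$.

Extend $W$ by zero outside $[-1,1]$. The extension is $C^1$, and truncation at $\pm1$ does not increase the energy. So every constrained minimizer is also an unconstrained one, and hence is a weak solution. By (1) it equals $u$. This proves (2).

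Since $u$ is continuous and $|u|<1$, we may take $\phi=\varepsilon\eta$ in (13). Dividing by $\varepsilon^2$ and letting $\varepsilon\to0$ gives (3). ∎

**Proof of Corollary D.** Let $u_\varepsilon$ be the saddle solution for $\kappa=0$ and $f(r)=(r-r^3)/\varepsilon$. The assumption on $K$ gives $\iint_{B\times B^c}K<\infty$ for every ball $B$. Compare $u_\varepsilon$ with the function equal to $1$ in $B$ and to $u_\varepsilon$ outside. This gives $\int_B(1-u_\varepsilon^2)^2\le C_B\,\varepsilon$. So $u_\varepsilon\to\operatorname{sign}z$ a.e. along a sequence $\varepsilon\to0$.

Let $F$ be a competitor with finite perimeter in $B$. Let $v_\varepsilon=1_F-1_{F^c}$ in $B$ and $v_\varepsilon=u_\varepsilon$ outside. Then $E(u_\varepsilon;B)\le E(v_\varepsilon;B)$, and $v_\varepsilon$ has no potential energy in $B$. Fatou's lemma on the left and dominated convergence on the right give $\operatorname{Per}_K(\mathcal O;B)\le\operatorname{Per}_K(F;B)$. ∎

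## 7. Proof of Theorem C

We follow the strategy of Jerison and Monneau [12], using the sliding method [1]. Lemma 1 holds in every dimension at least two, and $\beta$ does not depend on the dimension. Solutions therefore remain solutions when variables are added, and it suffices to take $d=9$.

Write points as $(x,h)\in\mathbb R^8\times\mathbb R$, and let $u$ be the saddle solution in $\mathbb R^8$. The kernel $J$ on $\mathbb R^9$ is positive and strictly radially decreasing.

**Step 1: a lower bound.** *There are $c_0,R_0>0$ with the following property. Let $w$, with $|w|\le1$, be antisymmetric in $h$, nonnegative for $h>0$, and not zero a.e. If $w=g(Jw)$ in $B_{R_0}\times(-R_0,R_0)$, then $Jw(0,1)\ge c_0$.*

On such functions $J$ acts through the positive symmetric kernel
$$J(x-\tilde x,h-\tilde h)-J(x-\tilde x,h+\tilde h),\qquad h,\tilde h>0.$$
In particular, $Jw>0$ for $h>0$. The proof of Lemma 3 applies to this kernel, with $\Pi$ a fixed large cube in $\{h>3\}$. Choose $R_0$ so that the equation holds in the unit neighbourhood of $\Pi$.

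By (4), $Jw\ge\frac12$ at some point of $\Pi$. By equicontinuity, $w\ge g(\frac14)$ on a ball of fixed radius about that point. Positivity of the kernel gives the bound.

**Step 2: a problem in a cylinder.** Let $Z=B_R\times(-H,H)$ and $\lambda\in[0,1]$. Consider functions $|w|\le1$ with
$$w=\begin{cases}g(Jw)&\text{in }Z,\\ \operatorname{sign}h&\text{if }|h|\ge H,\\ (1-\lambda)\,g(u(x))+\lambda\operatorname{sign}h&\text{if }|x|\ge R,\ |h|<H.\end{cases}\tag{14}$$
A solution exists by monotone iteration. We show that it is unique and nondecreasing in $h$.

Let $w_1,w_2$ be solutions, and put $w_1^\delta(x,h)=w_1(x,h+\delta)$ for $\delta\ge0$. The inequality $w_1^\delta\ge w_2$ holds automatically outside $B_R\times(-H,H-\delta)$. Call $\delta$ *good* if it holds everywhere. Every $\delta\ge2H$ is good. The set of good $\delta$ is closed, because the $w_i$ are continuous in $Z$.

Suppose $\delta>0$ is good. Just below the top of $Z$ we have $w_1^\delta=1>w_2$. Hence $Jw_1^\delta>Jw_2$ on the compact set $\overline Z$. This persists for nearby $\delta$, which are therefore good. It follows that every $\delta\ge0$ is good, which proves uniqueness and monotonicity.

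Let $v_\lambda=Jw$, where $w$ solves (14). By uniqueness,
$$v_\lambda(-x,h)=v_\lambda(x,h),\qquad v_\lambda(x^\star,-h)=-v_\lambda(x,h).\tag{15}$$
By uniqueness and equicontinuity, $v_\lambda(0,1)$ is continuous in $\lambda$.

**Step 3: the endpoints.** For $\lambda=1$ the solution is antisymmetric in $h$. So Step 1 gives $v_1(0,1)\ge c_0$ whenever $R,H\ge R_0$.

For $\lambda=0$, fix $R$ and let $H\to\infty$. Any subsequential limit $w$ is nondecreasing in $h$, solves $w=g(Jw)$ in $B_R\times\mathbb R$, and equals $g(u)$ elsewhere. Its limits $w^\pm(x)$ as $h\to\pm\infty$ solve $w^\pm=g(Jw^\pm)$ in $B_R\subset\mathbb R^8$ and equal $g(u)$ outside. By Proposition 8, $w^+=w^-=g(u)$. Hence $w=g(u)$, and $v_0(0,1)\to u(0)=0$.

**Step 4: the entire solution.** For each $R\ge R_0$, Steps 2 and 3 provide $H\ge R$ and $\lambda\in[0,1]$ with $v_\lambda(0,1)=c_0/2$. As $R\to\infty$, a subsequence converges locally uniformly to an entire solution $v=Jg(v)$. This solution is nondecreasing in $h$, satisfies (15), and has
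$$v(0,0)=0,\qquad v(0,1)=c_0/2.$$
It is not constant in $h$, so the positivity of $J$ makes it strictly increasing in $h$.

Suppose that $v(x,h)=\bar v(\xi\cdot x+\eta h)$. Then $\eta\ne0$ and $\bar v$ is strictly monotone. The first symmetry in (15) forces $\xi=0$, and the second then makes $v$ antisymmetric in $h$. Step 1, applied to $g(v)$, gives $v(0,1)\ge c_0$. This is a contradiction. ∎

For $(-\Delta)^\gamma v=v-v^3$, the solution is smooth with bounded derivatives [11, §2.1]. Differentiating $v=Jg(v)$ then gives $\partial_hv=J\big(g'(v)\partial_hv\big)>0$ everywhere, which is the hypothesis of De Giorgi's conjecture.
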